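# Known Pseudopolynomial Algorithms for Subset Sum are Still Probably Optimal

Claude

*Autonomous unpublished manuscript*

**Abstract**

The tight lower bound for SUBSET SUM was proved under the Strong Exponential Time Hypothesis for bounded clause width, whose refutation has recently been announced. We derive the bound from the hardness of SAT with clauses of arbitrary width. Assuming that SAT on $n$ variables and polynomially many clauses has no $(2-\delta)^n$ time algorithm, we show that for every $\epsilon>0$:

- SUBSET SUM with $N$ items and target $T$ has no $T^{1-\epsilon}N^{O(1)}$ time algorithm,
- PARTITION has no $(1-\alpha)$-approximation in $(1/\alpha)^{1-\epsilon}N^{O(1)}$ time,
- 0-1 INTEGER PROGRAMMING with $d$ equations and coefficients at most $\Delta$ has no $\Delta^{d-\epsilon}N^{O(1)}$ time algorithm,
- BICRITERIA PATH with numbers at most $|E|^\rho$ has no $O(|E|^{1+\rho-\epsilon})$ time algorithm,
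- DEADLINE SCHEDULING on $k$ machines with total processing time $P$ has no $P^{k-1-\epsilon}N^{O(1)}$ time algorithm.

Each bound meets a known algorithm, up to the $\epsilon$ in the exponent. The bounds also follow from the weaker assumption that MAX SAT, or satisfiability of $\mathsf{ACC}^0$ circuits, has no $(2-\delta)^n$ time algorithm.

## 1 Introduction

Bellman's $O(NT)$ time dynamic program for SUBSET SUM [5] is the standard example of a pseudopolynomial algorithm. Its dependence on the number $N$ of items has been improved several times. Bringmann [7] obtained running time $\tilde O(N+T)$, and Chan [9] derandomized this. Jin and Mao [18] recently achieved $O(N+\Delta^{1+o(1)})$, where $\Delta$ is the largest item; see also [12]. The dependence on the magnitude of the numbers has remained essentially linear. Similar dynamic programs solve integer programs with few equations, shortest path problems with two criteria, and many scheduling problems.

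Abboud, Bringmann, Hermelin and Shabtay [1] explained this barrier by a reduction from $k$-SAT. In October 2026, however, two manuscripts [14, 24] announced $2^{o(n)}$ time algorithms for $k$-SAT for every fixed $k$. This reopened the question of whether satisfiability is an obstacle to beating Bellman's algorithm.

We prove that it is. Suppose that for some $\epsilon>0$

- SUBSET SUM has a $T^{1-\epsilon}N^{O(1)}$ time algorithm, or
- PARTITION has a $(1-\alpha)$-approximation in $(1/\alpha)^{1-\epsilon}N^{O(1)}$ time, or
- for some $d\ge1$, 0-1 INTEGER PROGRAMMING has a $\Delta^{d-\epsilon}N^{O(1)}$ time algorithm, or
- for some $\rho>0$, BICRITERIA PATH with numbers at most $|E|^\rho$ has an $O(|E|^{1+\rho-\epsilon})$ time algorithm, or
- for some $k\geq 2$, DEADLINE SCHEDULING has a $P^{k-1-\epsilon}N^{O(1)}$ time algorithm.

Then there are $\delta,\gamma>0$ such that SAT and MAX SAT can be solved in $O(2^{(1-\delta)n})$ time on all formulas with at most $2^{\gamma n/\log n}$ clauses, of any width. Satisfiability of polynomial-size $\mathsf{ACC}^0$ circuits can then be decided in the same time.

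Our starting point is the method by which Lokshtanov, Marx and Saurabh [23] proved tight lower bounds for treewidth without sparsifying the formula. They divide the variables into groups and store the assignment of each group at almost the information-theoretic rate. Clause gadgets then consult the stored assignment. Clauses add to the size of the instance, but not to its width. We want the same effect with $\log T$ in the role of the width. The reduction of [1] instead reserves bits of the target for every constraint, and relies on the Sparsification Lemma [16] to keep their number small.

There are two difficulties. First, a clause may have variables in every group, and a gadget listing the joint assignments of these groups would need $2^n$ items. We therefore use the Chinese Remainder Theorem to store the assignment as a vector $\theta$ of $K$ integers, in such a way that each clause depends on a single linear form in $\theta$ with small coefficients. These forms are the rows of a matrix $A$, and the gadget of clause $j$ only has to announce the number $z_j=(A\theta)_j$.

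Second, the gadgets in a graph take turns in using a separator, whereas in a sum they all write to the same bits at once. Their errors might cancel. We prevent this with the observation that
$$z=A\theta\qquad\Longleftrightarrow\qquad A^{\mathsf T}z=A^{\mathsf T}A\theta\ \text{ and }\ \|z\|^2=\|A\theta\|^2 .$$
The right side consists of $K+1$ equations, however many clauses there are. Together they fit into barely more than $n$ bits.

**Complexity Assumption.** We use the following hypothesis, which we call CNF-SETH: for every $\delta>0$ there is a $c$ such that SAT on formulas with $n$ variables and at most $n^c$ clauses cannot be solved in $O(2^{(1-\delta)n})$ time. The announced algorithms for bounded width do not refute it; see [21, 28] for the status of such hypotheses. None of our proofs uses those algorithms.

Our conclusions are stronger than the failure of CNF-SETH, since they cover MAX SAT, $\mathsf{ACC}^0$, and far more than polynomially many clauses. They fall short in one respect. The assumption in [23] only excludes time $(2-\delta)^nm^{O(1)}$ for formulas with an arbitrary number $m$ of clauses. We do not refute that assumption, because we do not handle $m$ between $2^{\gamma n/\log n}$ and $2^{\gamma n}$.

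All our reductions are deterministic. A randomized algorithm for one of the problems would give a randomized algorithm for SAT.

**Related Work.** The closest work is [1], which proves the bounds for SUBSET SUM and BICRITERIA PATH under the bounded-width hypothesis. It excludes even a factor $2^{o(N)}$ in place of $N^{O(1)}$ for SUBSET SUM, which we do not. The corresponding bounds for integer programming and scheduling are due to Jansen and Rohwedder [17] and to Bringmann, Dürr and Węgrzycki [8]. They rest on the same hypothesis.

Cygan et al. [15] derived the SUBSET SUM bound from the Set Cover Conjecture, whose refutation has also been announced [13, 20]. Their argument extends to sets of logarithmic size. Hardness of that variant is not known to follow from hardness of SAT, and it contradicts the asymptotic rank conjecture [6]. The pathwidth hypotheses studied by Lampis and Vasilakis [22] lie on the other side of our problem: SUBSET SUM reduces to satisfiability on bounded pathwidth. We know of no earlier tight lower bound for SUBSET SUM from CNF-SETH.

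Several of our ingredients have precedents. Forcing numbers to be equal through their sum and their sum of squares goes back to Behrend [3], and is used for additive problems in [1, 2]. Chen [10] uses Chinese remaindering to pack Boolean vectors into few integers. The width reduction in Section 2 is Schuler's [26], in the form suited to MAX SAT [25]. What is new is the construction of Section 3, which verifies exponentially many linear forms at once. The later sections are short reductions from its outcome.

## 2 Preliminaries

Logarithms are binary, and $\|\cdot\|$ is the Euclidean norm. A formula is a list of $m$ clauses over $n$ variables. Clauses may be repeated, and we assume without loss of generality that no clause contains a variable twice. The *width* of a formula is the largest number of literals in a clause. We assume throughout that $n$ is sufficiently large.

In EXACT COUNT we are given a formula $\phi$ and an integer $0\le t\le m$, and we ask whether some assignment satisfies exactly $t$ clauses. We say that EXACT COUNT has a *fast algorithm* if there are $\delta,\gamma>0$ such that it can be solved in $O(2^{(1-\delta)n})$ time whenever $m\le 2^{\gamma n/\log n}$. This will be the conclusion of each of our theorems.

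A fast algorithm solves SAT by taking $t=m$, and so refutes CNF-SETH. It solves MAX SAT by trying every $t$. For circuits we use the following form of the theorem of Yao and of Beigel and Tarui [4].

**Proposition 1** ([27, Lemma 4.1]). *For every fixed depth and modulus there is a constant $e$ with the following property. From an $\mathsf{ACC}^0$ circuit of size $s\ge n$ one can compute, in $2^{O(\log^e s)}$ time, a list of conjunctions of literals and a set $Y$ of integers such that the circuit accepts exactly when the number of true conjunctions lies in $Y$.*

The negation of a conjunction is a clause. Satisfiability of a polynomial-size circuit therefore reduces to $2^{o(n)}$ instances of EXACT COUNT, each with quasipolynomially many clauses. A fast algorithm decides it in $O(2^{(1-\delta/2)n})$ time, with $\delta$ independent of the depth, the modulus and the size.

In a *weighted formula* each clause has a positive integer weight. The weight of an assignment is the total weight of the clauses that it satisfies. The next lemma shortens the clauses. It does not sparsify the formula.

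**Lemma 1.** *Given an instance $(\phi,t)$ of EXACT COUNT and an integer $w\ge1$, one can list at most $(n+1)(m+1)^{n/w}$ pairs $(\psi,t')$ such that:*

1. *each $\psi$ is a weighted formula over the same $n$ variables, of width at most $w$ and total weight at most $m(m+1)$;*
2. *$(\phi,t)$ is a yes-instance if and only if, for some pair, $\psi$ has an assignment of weight exactly $t'$.*

*The running time is $(m+1)^{n/w}(n+m)^{O(1)}$.*

*Proof.* We process the clauses in order while maintaining a partial assignment $\pi$. If the current clause is satisfied by $\pi$, or has at most $w$ unassigned literals, we call it *soft* and move on. Otherwise let $E$ be the disjunction of its first $w$ unassigned literals. We branch in two ways:

- (a) Replace the clause by $E$, call $E$ *hard*, and move on.
- (b) Extend $\pi$ so that all literals of $E$ are false, and stay at the current clause.

A path from the root to a leaf has at most $m$ branches of type (a), and some number $r\le n/w$ of type (b). No leaf's sequence of branches is a prefix of another's. Padding the sequences with (a)'s therefore shows that at most $\binom{m+r}{r}\le(m+1)^r$ leaves have a given $r$. The bounds on the length of the list and on the running time follow.

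Every assignment belongs to exactly one leaf, in the sense that it extends that leaf's $\pi$ and satisfies all its hard clauses. If the leaf has $u$ hard clauses, the number of clauses of $\phi$ that the assignment satisfies is $u$ plus the number of soft clauses that it satisfies.

Discard the leaf if $u>t$. Otherwise give hard clauses weight $m+1$ and soft clauses weight 1. There are at most $m$ soft clauses. Hence an extension of $\pi$ has weight $u(m+1)+(t-u)$ if and only if it satisfies all hard clauses and exactly $t-u$ soft ones. Finally, substitute $\pi$, delete the clauses whose value is now fixed, and subtract the weight of the true ones from this target. The result is $(\psi,t')$. □

Each of the remaining sections defines a problem, states the lower bound, and gives a construction. We then prove the construction correct and bound the size of its numbers.

## 3 Subset Sum

In SUBSET SUM we are given a list of $N$ positive integers, called items, and a target $T$. We ask whether some of the items sum to $T$. Let $S$ denote the sum of all items. We may assume $0\le T\le S$. The following theorem therefore also covers algorithms whose running time is stated in terms of $T$ or of the largest item.

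**Theorem 1.** *If SUBSET SUM can be solved in $S^{1-\epsilon}N^{O(1)}$ time for some $\epsilon>0$, then EXACT COUNT has a fast algorithm.*

**Construction.** Let $\psi$ be a weighted formula with clauses $C_1,\dots,C_m$, width at most $w\ge1$ and total weight at most $V\ge 2$. Let $0\le t\le V$ be the required weight. The construction depends on an integer $2\le K\le n$, to be chosen later.

We begin by encoding assignments. Put $h=\lceil\log n\rceil$ and $s=\lceil n/h\rceil$. Divide the variables into $s$ *packets* of size at most $h$. Reading an assignment to packet $i$ in binary gives a number $0\le y_i<2^h$. By the Prime Number Theorem there are distinct primes $q_1,\dots,q_s$ between $2^h$ and $2^{h+1}$.

Divide the packets into *groups* $F_1,\dots,F_K$, each with at most $\lceil s/K\rceil$ packets. The *code* of an assignment to $F_p$ is the unique integer $0\le\theta_p<\prod_{i\in F_p}q_i$ such that
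$$\theta_p\equiv y_i\pmod{q_i}\qquad\text{for all }i\in F_p .$$
Let $\Theta_p$ be the set of these codes. Assignments to all variables correspond bijectively to vectors $\theta\in\Theta_1\times\dots\times\Theta_K$. We will use the bounds
$$L=2^{(h+1)\lceil s/K\rceil},\qquad Q=2^{(h+1)w},\qquad R=KQL,\qquad M=VK^2Q^2 .$$
Every code is smaller than $L$.

Next we give each clause a linear form. Let $D_j$ be the set of packets that contain a variable of $C_j$. Since $|D_j|\le w$, the product of their primes is at most $Q$. For each $p$ we can therefore choose an integer $0\le A_{jp}<Q$ such that, for all $i\in D_j$,
$$A_{jp}\equiv\begin{cases}1&\text{if }i\in F_p\\0&\text{otherwise}\end{cases}\pmod{q_i}.$$
Then $\sum_pA_{jp}\theta_p\equiv y_i\pmod{q_i}$ for every $i\in D_j$. For an integer $z$, let $f_j(z)$ be the weight of $C_j$ if the residues $z\bmod q_i$, for $i\in D_j$, describe assignments to these packets that satisfy $C_j$. Otherwise let $f_j(z)=0$.

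We now make the columns of the matrix $A$ orthogonal. For each $p<p'$, append $\sum_{j\le m}A_{jp}A_{jp'}$ rows that have $1$ in column $p$, have $-1$ in column $p'$, and are zero elsewhere. Each such row lowers the inner product of these two columns by one and affects no other pair. For every appended row $j$, let $f_j$ be identically zero.

The final matrix $A$ has at most $m+\binom K2mQ^2\le M$ rows, and its entries have absolute value at most $Q$. Let $\mu_p\le MQ^2$ be the squared norm of column $p$. For the code $\theta$ of any assignment we have $|(A\theta)_j|\le R$ for all $j$, and
$$(A^{\mathsf T}A\theta)_p=\mu_p\theta_p,\qquad \|A\theta\|^2=\sum_p\mu_p\theta_p^2. \tag{1}$$
Moreover,
$$\text{the weight of the assignment is }\sum_j f_j\big((A\theta)_j\big). \tag{2}$$

We first describe the items as integer vectors. There are two kinds.

- An *anchor* $(p,x)$ for every group $p$ and every $x\in\Theta_p$. It selects the code of the group.
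- A *step* $(j,\sigma,r)$ for every row $j$ of $A$, every sign $\sigma\in\{-1,1\}$ and every $1\le r\le R$. The steps of row $j$ form the gadget of that row.

The vectors have $2K+3$ coordinates, in the order shown below. The second and third lines each stand for $K$ coordinates, indexed by $i=1,\dots,K$. A bracket is 1 if its condition holds and 0 otherwise.

| Coordinate | Anchor $(p,x)$ | Step $(j,\sigma,r)$ | Target | Base |
|---|---|---|---|---|
| count | $1$ | $0$ | $K$ | $KL+1$ |
| group $i$ | $[i=p]$ | $0$ | $1$ | $K+1$ |
| linear $i$ | $-[i=p]\,\mu_px$ | $\sigma A_{ji}$ | $0$ | $2MRQ+1$ |
| value | $0$ | $f_j(\sigma r)-f_j(\sigma(r-1))$ | $t-\sum_jf_j(0)$ | $(2MR+1)V+1$ |
| square | $-\mu_px^2$ | $2r-1$ | $0$ | none |

For an integer $|z|\le R$, the *walk to $z$* in row $j$ is the set of steps $(j,\operatorname{sign}z,r)$ with $1\le r\le|z|$. It contributes $zA_{ji}$ to linear coordinate $i$, contributes $f_j(z)-f_j(0)$ to the value coordinate, and contributes $z^2$ to the square coordinate.

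Let $B_1,\dots,B_{2K+2}$ be the bases in the table. We turn each vector $v$, including the target, into the integer
$$Z(v)=\sum_{i=1}^{2K+3}v_i\,B_1\cdots B_{i-1}.$$
Some of these integers are negative. We replace each negative item $a$ by $|a|$ and add $|a|$ to the target. Selecting the new item corresponds to omitting the old one, so the answer does not change. Items equal to zero are deleted. If the resulting target lies outside $[0,S]$, we output a trivial no-instance. This completes the construction. In the next two lemmas we work with the signed integers.

**Lemma 2.** *If $\psi$ has an assignment of weight $t$, then some items sum to the target.*

*Proof.* Let $\theta$ be the code of the assignment and let $z=A\theta$. Select the anchors $(p,\theta_p)$ and, in every row $j$, the walk to $z_j$. The count and group coordinates agree with the target. By (1), linear coordinate $p$ sums to $(A^{\mathsf T}z)_p-\mu_p\theta_p=0$, and the square coordinate sums to $\|z\|^2-\sum_p\mu_p\theta_p^2=0$. By (2), the value coordinate sums to $t-\sum_jf_j(0)$. Thus the vectors sum to the target vector, and $Z$ is linear. □

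**Lemma 3.** *If some items sum to the target, then $\psi$ has an assignment of weight $t$.*

*Proof.* Let $e$ be the sum of the selected vectors minus the target vector, so that $Z(e)=0$. We first show that $e=0$. If $i\le 2K+2$ and $e_1=\dots=e_{i-1}=0$, then $B_i$ divides $e_i$. It is then enough to check that $|e_i|<B_i$. We go through the coordinates in order.

- There are at most $KL$ anchors, so the error in the count coordinate has absolute value at most $KL$. Hence it is zero, and exactly $K$ anchors are selected.
- The error in each group coordinate now has absolute value at most $K$. Hence exactly one anchor $(p,\theta_p)$ is selected for each $p$.
- In a linear coordinate, the steps contribute at most $MRQ$ in absolute value. The one relevant anchor contributes at most $MQ^2L\le MRQ$.
- In the value coordinate, the target and each of the at most $2MR$ steps have absolute value at most $V$.

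So all coordinates of $e$ except the last vanish, and $Z(e)=0$ forces the last to vanish too.

The anchors give the code $\theta$ of an assignment. In row $j$, let $u_j^+$ and $u_j^-$ be the numbers of selected steps with positive and negative sign, and put $z_j=u_j^+-u_j^-$. Let $c_j$ be the contribution of these steps to the square coordinate. Any $u$ distinct positive odd numbers sum to at least $u^2$, with equality only for the first $u$ of them. Therefore
$$c_j\ \ge\ (u_j^+)^2+(u_j^-)^2\ \ge\ z_j^2, \tag{3}$$
and $c_j=z_j^2$ holds only if the selected steps of row $j$ are exactly the walk to $z_j$.

By (1), the linear coordinates say that $A^{\mathsf T}z=A^{\mathsf T}A\theta$, and the square coordinate says that $\sum_jc_j=\|A\theta\|^2$. Consequently
$$0\ \le\ \|z-A\theta\|^2=\|z\|^2-2\theta^{\mathsf T}A^{\mathsf T}z+\|A\theta\|^2=\|z\|^2-\|A\theta\|^2=\sum_j(z_j^2-c_j)\ \le\ 0 .$$
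Thus $z=A\theta$, and equality holds in (3) for every $j$. In every row the selected steps are the walk to $(A\theta)_j$. The value coordinate now reads $\sum_jf_j((A\theta)_j)=t$. By (2), the assignment with code $\theta$ has weight $t$. □

**Lemma 4.** *Let $\lambda=w\log n+\log V$. There is an absolute constant $c\geq 1$ such that the construction takes time at most $2^{c(n/K+\lambda)}$, and*
$$\log N\le c\Big(\frac nK+\lambda\Big),\qquad \log S\le n+c\Big(\frac nK+\frac n{\log n}+K\lambda\Big).$$

*Proof.* The logarithms of $K$, $Q$, $M$ and $V$ are all $O(\lambda)$. Also $\log R=\log L+O(\lambda)$, and
$$\log L\le\frac nK\Big(1+\frac1h\Big)+2(h+1). \tag{4}$$
There are $N\le KL+2MR\le3MR$ items, and each can be computed in time polynomial in $n$, $m$ and $\lambda$. This gives the bounds on $N$ and on the running time.

Let $\Pi$ be the product of all bases. Exactly $K+2$ of the bases involve $L$, each linearly. Hence $\log \Pi\le(K+2)\log L+O(K\lambda)$. In every item, each coordinate except the last is smaller in absolute value than its base, and the last is at most $2MR^2$ in absolute value. Every item is therefore at most $3MR^2\,\Pi$, and $S\le9M^2R^3\,\Pi$. It follows that
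$$\log S\le(K+5)\log L+O(K\lambda),$$
and (4) gives the claim. □

We record the complete reduction, since it is needed again in Section 5.

**Lemma 5.** *For every $\eta>0$ there is a $\gamma>0$ with the following property. An instance of EXACT COUNT with $m\le2^{\gamma n/\log n}$ can be transformed, in time $2^{\eta n}$, into a list of SUBSET SUM instances, each with $S\le2^{(1+\eta)n}$. The given instance is a yes-instance if and only if one of the listed instances is.*

*Proof.* We may assume $m\ge1$. Put
$$K=\max\{2,\lceil8c/\eta\rceil\},\qquad g=\lceil8/\eta\rceil,\qquad \gamma=\frac{\eta}{8cKg}.$$
Apply Lemma 1 with $w=\lceil g\log(m+1)\rceil$. It yields at most $(n+1)2^{\eta n/8}$ pairs. Let $V=m(m+1)$, discard the pairs whose required weight lies outside $[0,V]$, and apply the construction to the others. Correctness follows from Lemmata 1, 2 and 3.

We have $\lambda\le g\gamma n+o(n)$, so both $cn/K$ and $cK\lambda$ are at most $\eta n/8+o(n)$. By Lemma 4, each instance is built in time $2^{\eta n/4+o(n)}$ and satisfies $\log S\le n+\eta n/4+o(n)$. The total time is $2^{3\eta n/8+o(n)}\le 2^{\eta n}$. □

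*Proof (of Theorem 1).* Suppose that SUBSET SUM can be solved in $O(S^{1-\epsilon}N^b)$ time, where $0<\epsilon<1$ and $b\ge1$. Apply Lemma 5 with $\eta=\epsilon/(2b+4)$. There are at most $2^{\eta n}$ instances, each with at most $2^{\eta n}$ items. Solving all of them takes time
$$O\big(2^{\eta n}\cdot2^{(1+\eta)(1-\epsilon)n}\cdot2^{b\eta n}\big)\le O\big(2^{(1-\epsilon/2)n}\big).\qquad\square$$

For polynomially many clauses, far fewer items suffice. In that case $w=O(\log n)$ and $\lambda=O(\log^2n)$. Taking $K=\lceil n/\log^3n\rceil$ in Lemma 4 gives $\log N=O(\log^3n)$ and $\log S\le n+O(n/\log n)$. Hence CNF-SETH also excludes running time $S^{1-\epsilon}\,2^{(\log N)^{O(1)}}$.

In PARTITION the goal is to maximize a subset sum that does not exceed half of the total. A $(1-\alpha)$-approximation can be computed in $\tilde O(N+1/\alpha)$ time [11].

**Corollary 1.** *If PARTITION can be $(1-\alpha)$-approximated in $(1/\alpha)^{1-\epsilon}N^{O(1)}$ time for some $\epsilon>0$, then EXACT COUNT has a fast algorithm.*

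*Proof.* Take an instance of SUBSET SUM. Replacing $T$ by $S-T$ if necessary, assume $T\le S/2$. Add the item $S-2T$ if it is positive. The optimum of the PARTITION instance is $S-T$ if and only if the original instance has a solution. An approximation with $\alpha=1/(2S)$ decides this, and Theorem 1 applies. □

## 4 Integer Programming

Fix $d\ge1$. In 0-1 INTEGER PROGRAMMING we are given vectors $v_1,\dots,v_N\in\{0,\dots,\Delta\}^d$ and a vector $b\in\{0,\dots,N\Delta\}^d$. We ask whether some of the $v_g$ sum to $b$. Dynamic programming over the partial sums takes $\Delta^dN^{O(1)}$ time.

**Theorem 2.** *If, for some $d\ge1$ and $\epsilon>0$, 0-1 INTEGER PROGRAMMING can be solved in $\Delta^{d-\epsilon}N^{O(1)}$ time, then EXACT COUNT has a fast algorithm.*

**Construction.** We split numbers into digits, as in [17]. Given an instance of SUBSET SUM, put $B=\lceil(S+1)^{1/d}\rceil$ and $\Delta=B-1$. Replace every item by the vector of its $d$ digits in base $B$, least significant first. Let $T_1,\dots,T_d$ be the digits of $T$. For every choice of carries $c_1,\dots,c_{d-1}\in\{0,\dots,N\}$, with $c_0=c_d=0$, put
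$$b_i=T_i+Bc_i-c_{i-1}.$$
We create one program for each resulting $b$ that lies in $\{0,\dots,N\Delta\}^d$.

**Lemma 6.** *The SUBSET SUM instance has a solution if and only if one of the programs has a solution.*

*Proof.* For every choice of carries, $\sum_iB^{i-1}b_i=T$. So a solution of any of the programs solves the original instance. Conversely, suppose that some items sum to $T$, and let $b$ be the sum of their digit vectors. Adding the items digit by digit produces the carries $c_i=\lfloor(b_i+c_{i-1})/B\rfloor$ and the remainders $T_i$. By induction $c_i\le N$, and $c_d=0$ because $T<B^d$. Hence this $b$ is on our list. □

*Proof (of Theorem 2).* We may assume $\epsilon<1$. There are at most $(N+1)^{d-1}$ programs, and $\Delta=O(S^{1/d})$. The assumed algorithm therefore solves SUBSET SUM in $S^{1-\epsilon/d}N^{O(1)}$ time. Now apply Theorem 1. □

## 5 Bicriteria Path

In BICRITERIA PATH we are given a directed graph with edge set $E$, a source and a sink. Each edge has a nonnegative integer length and cost. We ask for a path from the source to the sink whose length and cost are within given budgets. If all numbers are at most $|E|^\rho$, Joksch's dynamic program [19] solves the problem on acyclic graphs in $O(|E|^{1+\rho})$ time.

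**Theorem 3.** *Fix $\rho>0$. Suppose that for some $\epsilon>0$, BICRITERIA PATH can be solved in $O(|E|^{1+\rho-\epsilon})$ time on acyclic graphs in which all numbers are at most $|E|^\rho$. Then EXACT COUNT has a fast algorithm.*

**Construction.** Following [1], we place many SUBSET SUM instances side by side. Let $\eta>0$ be small, and let $\gamma$ be given by Lemma 5. Consider an instance of EXACT COUNT with $m\le2^{\gamma'n/\log n}$, where $\gamma'=\gamma\rho/(1+\rho)$.

Put $n_1=\lceil\rho n/(1+\rho)\rceil$. For each assignment to the first $n-n_1$ variables, substitute it into the formula and adjust $t$. The remaining formula has $n_1$ variables and at most $2^{\gamma n_1/\log n_1}$ clauses, so we can apply Lemma 5 to it. Every resulting instance satisfies $S\le Y$, where $Y=\lceil2^{n_1+\eta n}\rceil$.

For each instance we make a chain from the source to the sink. An item $a$ becomes two parallel edges, with (length, cost) equal to $(a,0)$ and $(0,a)$. The chain ends with an edge $(Y-T,\ Y-S+T)$. Both budgets are $Y$. Finally, we add isolated edges until $|E|^\rho\ge Y$. Parallel edges can be subdivided if a simple graph is required.

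**Lemma 7.** *A path within both budgets exists if and only if the EXACT COUNT instance is a yes-instance.*

*Proof.* A path chooses one chain and a subset of its items, say of sum $X$. Its length is $X+Y-T$, and its cost is $(S-X)+Y-S+T$. Both are at most $Y$ if and only if $X=T$. The claim follows from Lemma 5. □

*Proof (of Theorem 3).* We may assume $\epsilon\le\rho$. The chains have $O(2^{n/(1+\rho)+\eta n})$ edges in total, and $Y^{1/\rho}=O(2^{n/(1+\rho)+\eta n/\rho})$. Building and solving the instance therefore takes time
$$2^{(1-\epsilon/(1+\rho))n+O(\eta n)},$$
where the hidden constant depends only on $\rho$. For small enough $\eta$ this is a fast algorithm. □

## 6 Deadline Scheduling

Fix $k\ge2$. In DEADLINE SCHEDULING we are given $N$ jobs with processing times and deadlines. We ask whether they can all be completed on time, without preemption, on $k$ identical machines. Let $P$ be the total processing time. Considering the jobs in order of deadline and remembering the loads of $k-1$ machines takes $P^{k-1}N^{O(1)}$ time.

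The lower bound below also applies to minimizing the number of late jobs. By reversing time, it applies to minimizing the makespan with release dates.

**Theorem 4.** *If, for some $k\ge2$ and $\epsilon>0$, DEADLINE SCHEDULING can be solved in $P^{k-1-\epsilon}N^{O(1)}$ time, then EXACT COUNT has a fast algorithm.*

**Construction.** As in [8], the jobs come in batches that must be spread evenly over the machines. Take an instance of 0-1 INTEGER PROGRAMMING with $N$ vectors and $d=k-1$. Append $N$ zero vectors. If there is a solution, there is now one that uses exactly $N$ of the vectors $v_1,\dots,v_{2N}$. Extend every $v_g$, and also $b$, by a $k$-th coordinate that makes its coordinates sum to zero. Indices $i\in\{1,\dots,k\}$ are read cyclically.

For each $g$, put $a_{g,i}=v_{g,1}+\dots+v_{g,i-1}$. Then $0\le a_{g,i}\le d\Delta$, and $a_{g,i+1}=a_{g,i}+v_{g,i}$ for all $i$, including $i=k$. Define
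$$U=2Nd\Delta+1,\qquad H=U(2N+1)^k,\qquad e_i=(2N+1)^{i-1},\qquad \beta_i=b_i+\sum_ga_{g,i}.$$
If the program has a solution, each $\beta_i$ is a sum of $2N$ of the numbers $a_{g,i'}$. So we answer no unless $0\le\beta_i<U$ for all $i$. Put $\ell_i=\beta_i+UN(e_i+e_{i+1})$, and note that $\ell_i<H$.

Batch $g$ consists of $k$ jobs $(g,1),\dots,(g,k)$, all with deadline $(g+1)H-1$. Job $(g,i)$ has *class* $i$ and *excess* $a_{g,i}+Ue_i$. Its processing time is $H$ plus its excess. We also add $k$ *closing jobs* with deadline $(2N+2)H$. The $i$-th closing job has processing time $2H-\ell_i$.

Any set with at most one job from each batch has total excess less than $H$. The total excess of all batches is $\sum_i\ell_i$. Hence $P=k(2N+2)H$.

**Lemma 8.** *If the program has a solution, then all deadlines can be met.*

*Proof.* Take a solution that uses exactly $N$ vectors. Machine $i$ receives job $(g,i+1)$ if $v_g$ is used, and job $(g,i)$ otherwise. Its total excess is then $\ell_i$. It runs these jobs in order of $g$, so the job from batch $g$ finishes before time $gH+H$. It then runs closing job $i$, which finishes at time $(2N+2)H$. □

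**Lemma 9.** *If all deadlines can be met, then the program has a solution.*

*Proof.* The $kg$ jobs of the first $g$ batches each take time at least $H$, and all finish before time $(g+1)H$. Each machine therefore runs at most $g$ of them, and hence exactly $g$. So each machine runs one job from every batch, and these jobs take total time less than $(2N+1)H$.

Since $P=k(2N+2)H$, every machine has load exactly $(2N+2)H$. Each must therefore run a closing job, and so runs exactly one. Give the name $i$ to the machine that runs closing job $i$. Its total excess is $\ell_i$.

Compare this total with $\ell_i$ modulo $U$, and then compare the quotients in base $2N+1$. We find that the numbers $a_{g,i'}$ of the jobs on machine $i$ sum to $\beta_i$, and that all these jobs have class $i$ or $i+1$.

Consider one batch. If some machine $i$ receives its job of class $i+1$, then machine $i+1$ must receive its job of class $i+2$, and so on around the cycle. Call such a batch *shifted*. In any other batch, every machine $i$ receives the job of class $i$. Thus, for every $i$,
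$$\beta_i=\sum_ga_{g,i}+\sum_{g\text{ shifted}}v_{g,i}.$$
The vectors of the shifted batches sum to $b$. □

*Proof (of Theorem 4).* We may assume $\epsilon<1$. There are $k(2N+1)$ jobs, and $P\le\Delta\cdot(2N+2)^{O(k)}$. By Lemmata 8 and 9, the assumed algorithm solves 0-1 INTEGER PROGRAMMING in $\Delta^{d-\epsilon}N^{O(1)}$ time. Now apply Theorem 2. □

## 7 Conclusion

The optimality of Bellman's algorithm needs neither sparsification nor the hardness of $k$-SAT. A target of barely more than $n$ bits can store an assignment and verify nearly exponentially many clauses against it. A polynomial improvement in the dependence on the target would therefore give exponentially faster algorithms for SAT, MAX SAT and $\mathsf{ACC}^0$ satisfiability. We close with some questions.

- Can the reduction handle $2^{\gamma n}$ clauses? This would base our bounds on exactly the assumption of [23]. The factor $\log n$ is lost because reading one variable requires reading a residue modulo a prime of about $\log n$ bits.
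- Does CNF-SETH give the same lower bound when items may be used repeatedly? Inequality (3) depends on each step being available only once.
- Does BIN PACKING with $k$ bins of capacity $T$ require time $T^{k-1-o(1)}$? Section 6 relies on deadlines to keep the batches apart.

## References

[1] A. Abboud, K. Bringmann, D. Hermelin and D. Shabtay. SETH-based lower bounds for Subset Sum and Bicriteria Path. *ACM Trans. Algorithms* 18(1), 2022.

[2] A. Abboud, K. Lewi and R. Williams. Losing weight by gaining edges. *ESA*, 2014.

[3] F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proc. Natl. Acad. Sci. USA* 32, 1946.

[4] R. Beigel and J. Tarui. On ACC. *Computational Complexity* 4, 1994.

[5] R. Bellman. *Dynamic Programming*. Princeton University Press, 1957.

[6] A. Björklund, R. Curticapean, T. Husfeldt, P. Kaski and K. Pratt. Fast deterministic chromatic number under the asymptotic rank conjecture. *SODA*, 2025.

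[7] K. Bringmann. A near-linear pseudopolynomial time algorithm for Subset Sum. *SODA*, 2017.

[8] K. Bringmann, A. Dürr and K. Węgrzycki. Tight (S)ETH-based lower bounds for pseudopolynomial algorithms for bin packing and multi-machine scheduling. arXiv:2603.12999, 2026.

[9] T. M. Chan. Derandomizing pseudopolynomial algorithms for Subset Sum. arXiv:2601.01390, 2026.

[10] Lijie Chen. On the hardness of approximate and exact (bichromatic) maximum inner product. *CCC*, 2018.

[11] Lin Chen, J. Lian, Y. Mao and G. Zhang. Approximating Partition in near-linear time. *STOC*, 2024.

[12] Lin Chen, Y. Mao and G. Zhang. Subset Sum and integer programming feasibility test in near-optimal time. arXiv:2610.12953, 2026.

[13] Lin Chen, Y. Mao and G. Zhang. Refuting the Set Cover Conjecture via decision sparsification. arXiv:2612.05587, 2026.

[14] Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Manuscript, October 2026.

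[15] M. Cygan, H. Dell, D. Lokshtanov, D. Marx, J. Nederlof, Y. Okamoto, R. Paturi, S. Saurabh and M. Wahlström. On problems as hard as CNF-SAT. *ACM Trans. Algorithms* 12(3), 2016.

[16] R. Impagliazzo, R. Paturi and F. Zane. Which problems have strongly exponential complexity? *J. Comput. Syst. Sci.* 63(4), 2001.

[17] K. Jansen and L. Rohwedder. On integer programming, discrepancy, and convolution. *Math. Oper. Res.* 48(3), 2023.

[18] C. Jin and X. Mao. Subset Sum in almost-linear time. arXiv:2610.20742, 2026.

[19] H. C. Joksch. The shortest route problem with constraints. *J. Math. Anal. Appl.* 14, 1966.

[20] T. Koana, S. Kumabe and J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.

[21] M. Kundu, F. Panolan, S. Saurabh, J. Xue and M. Zehavi. After ETH: Foundations of subexponential parameterized algorithms. arXiv:2612.03668, 2026.

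[22] M. Lampis and M. Vasilakis. The Primal Pathwidth ETH. arXiv:2612.30809, 2026.

[23] D. Lokshtanov, D. Marx and S. Saurabh. Known algorithms on graphs of bounded treewidth are probably optimal. *SODA*, 2011.

[24] OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.

[25] T. Sakai, K. Seto and S. Tamaki. Solving sparse instances of Max SAT via width reduction and greedy restriction. *Theory Comput. Syst.* 57(2), 2015.

[26] R. Schuler. An algorithm for the satisfiability problem of formulas in conjunctive normal form. *J. Algorithms* 54(1), 2005.

[27] R. Williams. Nonuniform ACC circuit lower bounds. *J. ACM* 61(1), 2014.

[28] J. Wu and K. Xu. A phase transition from subexponential to near-exhaustive time in SAT. arXiv:2612.38461, 2026.
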